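\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\KS}{{\rm\bf (KS)}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Type I blow-up and absence of spikes]
{Type I blow-up, self-similarity and absence of spikes for the critical degenerate Keller--Segel equation}
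\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the finite time singularities of the Keller--Segel equation with mass critical porous medium diffusion in $\R^N$, $N\geq 3$. With no symmetry or size assumption on the data, we prove that every blow-up is of type I, takes place at finitely many points and is self-similar along subsequences. Each point absorbs strictly more than the critical mass. Thus the type II concentration of stationary states, which governs the planar equation, never occurs in higher dimension. The proof carries over to the flow the spikes analysis of Bartolucci--Jevnikar--Wu (2024) for the plasma problem. A spike would carry exactly the critical mass and would be surrounded by a vacuum. No mass can leak through this vacuum, which prevents the spike from shrinking.
\end{abstract}
\maketitle

\section{\bf Introduction}

Let $N\geq 3$, let $\omega_N$ be the volume of the unit ball and set
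$$
m=2-\frac2N,\qquad p=\frac1{m-1}=\frac N{N-2},\qquad \Gamma(x)=\frac{|x|^{2-N}}{N(N-2)\omega_N}.
$$
Given $0\leq\rho_0\in L^1\cap L^\infty(\R^N)$, with mass $M>0$ and finite second moment, we study
$$
\left\{\begin{array}{ll}
\pa_t\rho=\Delta\rho^m-\dv(\rho\nabla c)&\mbox{in }\R^N\times(0,T),\\[1mm]
c=\Gamma*\rho,\qquad \rho(\cdot,0)=\rho_0.&
\end{array}\right.\qquad\KS
$$
The velocity $v$ is defined by $\rho v=\rho\nabla c-\nabla\rho^m$. The pressure and the free energy of a density $h$ are
$$
P[h]=(p+1)h^{m-1},\qquad \F[h]=p\int h^m-\frac12\int h\,\Gamma*h .
$$
The equation models chemotaxis with crowding effects, as well as an overdamped self-gravitating gas at the Chandrasekhar exponent, see the surveys \cite{B,CCY}. It is invariant under the mass preserving scaling $r^N\rho(rx,r^Nt)$, and it is therefore the counterpart of the classical planar model, where $N=2$ and $m=1$.

We denote by $V$ the Lane--Emden stationary state. This is the continuous radial function, positive exactly in a ball, which satisfies $-\Delta P[V]=V$ in that ball and $V(0)=1$. The critical mass is $M_c=\int V$. We will use the following known facts.

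\medskip
\noindent{\bf Theorem A.} (\cite{S1,BCL,BRB}) {\it There is a unique maximal weak solution $0\leq\rho\in C([0,T);L^1)$ of \KS\ such that, for each $T'<T$, $\rho$ is bounded on $\R^N\times[0,T']$ and $\rho^m\in L^2(0,T';H^1)$. It has mass $M$ and finite second moment, and
$$
\F[\rho(t_2)]+\int_{t_1}^{t_2}\!\!\int\rho|v|^2\leq\F[\rho(t_1)],\qquad 0\leq t_1<t_2<T.
$$
If $T<+\infty$, then $\rho$ is unbounded.}

\medskip
\noindent{\bf Theorem B.} (\cite{BCL}) {\it If $0\leq h\in L^1\cap L^m(\R^N)$, then
$$
\F[h]\geq p\Big(1-\big(\|h\|_1/M_c\big)^{\frac2N}\Big)\int h^m .
$$}

Solutions are global if $M\leq M_c$. They blow up in finite time if $\F[\rho_0]<0$ (\cite{BCL}), or if they are radial and $M>M_c$ (\cite{BK}).

\medskip
\noindent{\bf Definition.} {\it Let $T<+\infty$. The {\bf blow-up set} $\Sigma$ consists of those $z\in\R^N$ such that $\rho$ is unbounded in every neighborhood of $(z,T)$. The blow-up is of {\bf type I} if $(T-t)\|\rho(t)\|_\infty$ is bounded, and of {\bf type II} otherwise.}

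\medskip
In the plane, blow-up is of type II: stationary states concentrate below the self-similar scale and produce Dirac masses which are multiples of the critical mass. We refer to \cite{HV,SS,Su} and, for the radial dynamics, to the recent classification \cite{BC}.

Much less is known for $N\geq3$. The question whether the quantized mechanism survives was pursued by Suzuki--Takahashi, who proved that the type II blow-up points are finitely many (\cite{ST}). Sugiyama (\cite{S2,S3}) obtained $\eps$-regularity theorems and applied them to the size of $\Sigma$ and to the formation of Dirac masses. The delicate point in such applications is the weak continuity of $\rho$ up to time $T$, which is an assumption in \cite{S2}. Numerical evidence of a nearly self-similar collapse with a fixed mass was reported in \cite{YB}. On the other hand there exist exact radial self-similar solutions, whose masses fill an interval to the right of $M_c$ (\cite{BL,SV}). As far as we know, it has remained open which of these two behaviors a general solution can follow, and in particular whether type II blow-up exists. We settle this problem.

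\begin{definition}\label{def:eq}
Let $\kappa\geq0$. A {\bf $\kappa$-equilibrium} is a measure $\mu=\sum_{i=1}^ka_i\delta_{y_i}+U$, with $k\geq0$ and $a_i>0$, such that:
\begin{itemize}
\item $U\geq0$ is continuous, has compact support and vanishes near each $y_i$;
\item $P[U]-\Gamma*\mu-\frac\kappa2|y|^2$ is locally constant in the ``plasma region'' $\{U>0\}$;
\item $\nabla\Gamma*(\mu-a_i\delta_{y_i})(y_i)+\kappa y_i=0$ for each $i$.
\end{itemize}
A {\bf profile} is a nonzero $\frac1N$-equilibrium without atoms.
\end{definition}

Any profile $U$ generates the solution $(T-t)^{-1}U((T-t)^{-1/N}x)$. Our main result is the following.

\begin{theorem}\label{main}
Let $N\geq3$ and let $\rho$ be any solution of \KS\ with $T<+\infty$. Put $\lm(t)=(T-t)^{1/N}$. Then:
\begin{itemize}
\item[(i)] {\rm [Type I]}
$$
1\leq\liminf_{t\to T}(T-t)\|\rho(t)\|_\infty\leq\limsup_{t\to T}(T-t)\|\rho(t)\|_\infty<+\infty .
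$$
\item[(ii)] {\rm [Collapse]} The set $\Sigma$ is finite and not empty and, as $t\to T$,
$$
\rho(t)\wto\sum_{z\in\Sigma}M_z\delta_z+f,\qquad\mbox{with } M_z>M_c,
$$
where $0\leq f\in L^1(\R^N)\cap C(\R^N\setminus\Sigma)$.
\item[(iii)] {\rm [Self-similarity]} Any sequence $t_n\to T$ has a subsequence along which, for each $z\in\Sigma$ and with $\lm_n=\lm(t_n)$, the functions $\lm_n^N\rho(z+\lm_ny,t_n)$ converge locally uniformly to a profile $U_z$ of mass $M_z$, and
$$
\Big\|\rho(t_n)-f-\sum_{z\in\Sigma}\lm_n^{-N}U_z\Big(\frac{\cdot-z}{\lm_n}\Big)\Big\|_{L^1(\R^N)}\to0 .
$$
Each component of $\{U_z>0\}$ carries more mass than $M_c$.
\end{itemize}
\end{theorem}

In particular, if $M<2M_c$ there is one blow-up point, its profiles have a connected plasma region, and $M_z$ is never a multiple of $M_c$. By \cite{BL}, the constant $M_c$ in (ii) is optimal. We also find that the free energy always diverges, at an exact rate.

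\begin{corollary}\label{cor}
In the situation of Theorem \ref{main}, for any family of profiles as in {\rm (iii)},
$$
\lim_{t\to T}(T-t)^{1-\frac2N}\F[\rho(t)]=-\frac1{N(N-2)}\sum_{z\in\Sigma}\int|y|^2U_z<0 .
$$
\end{corollary}

The planar theory starts from the bound $|\frac d{dt}\int\varphi\rho|\leq C\|D^2\varphi\|_\infty$ (\cite{SS}). For $N\geq3$ the same computation produces $\int\rho^m$ and $\int\rho c$, which both blow up. We replace it with the following estimate, whose exponent is optimal in view of the self-similar solutions.

\begin{theorem}\label{modulus}
For each $\varphi\in C_c^\infty(\R^N)$ there is $C=C(N,M,\varphi)$ such that any solution of \KS\ satisfies
$$
\Big|\int\varphi\Big(\frac{x-x_0}R\Big)\big(\rho(x,t)-\rho(x,t')\big)\,dx\Big|\leq C\,\frac{|t-t'|^{1/N}}R
$$
for all $x_0\in\R^N$, $R>0$ and $t,t'\in[0,T)$.
\end{theorem}

Let us explain where the method comes from. In its plasma region, the pressure of a stationary state solves $-\Delta P=(p+1)^{-p}[P]_+^p$. This is the free boundary equation of plasma physics, at the endpoint exponent studied by Wang--Ye (\cite{WY}). For $1<p<\frac N{N-2}$, Bartolucci--Jevnikar--Wu (\cite{BJW}), building on \cite{BM,LS}, describe its singular limits by means of a Minimal Mass Lemma, a Vanishing Lemma, the classification of entire solutions and a vectorial Pohozaev identity. They also estimate the energy of the plasma region by applying the isoperimetric inequality to the level sets. We follow this scheme for rescalings of $\rho(t)$. Since these are only approximate equilibria, all the steps have to be proved anew.

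The decisive feature of \cite{BJW} is that around a spike the density is exactly zero, rather than just small. Its dynamical counterpart is the Trapping Lemma (Lemma \ref{trap}): the mass of a spike cannot decrease. By quantization this mass tends to $M_c$, so it never exceeds $M_c$. A local version of the second moment argument used in \cite{BCL} for $M=M_c$ then yields a contradiction. There is no vacuum when $m=1$, which accounts for the contrast with the plane.

We do not prove that $U_z$ is independent of the subsequence, and we leave this as a question.

\medskip
\noindent{\bf OPEN PROBLEM.} Is the profile at a blow-up point unique?

\medskip
Theorem \ref{modulus} is proved in section \ref{sec2}. Section \ref{sec3} contains the Vanishing Lemma and the finiteness of $\Sigma$. In section \ref{sec4} we show that the rescaled solution is almost stationary, and in section \ref{sec5} we describe its limits. Spikes are excluded in section \ref{sec6}, which ends with the proofs of Theorem \ref{main} and Corollary \ref{cor}.

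\section{\bf The proof of Theorem \ref{modulus}}\label{sec2}

Up to the end of the proof of Lemma \ref{vanish}, constants depend only on $N$ and $M$. Weak convergence of measures is tested against $C_c(\R^N)$. We need the interior continuity estimate for porous medium equations with drift.

\medskip
\noindent{\bf Theorem C.} (\cite{D,KZ}) {\it Let $h\geq0$ be a weak solution of $\pa_th=\Delta h^m-\dv(hB)$ in $Q=B_r\times(-\tau,0]$, with $h+|B|\leq K$. On each compact subset of $Q$, $h$ has a modulus of continuity which depends only on that subset and on $N,r,\tau,K$.}

\medskip
In particular $\rho$ is continuous for $t>0$. We also recall that, if $0\leq h\leq\ell^{-N}$ and $\int h\leq a$, then
\begin{equation}\label{pot}
\Gamma*h\leq Ca^{\frac2N}\ell^{2-N},\qquad|\nabla\Gamma*h|\leq Ca^{\frac1N}\ell^{1-N}.
\end{equation}

\begin{lemma}[Minimal Mass Lemma]\label{minmass}
There is $\eps_0>0$ such that, if $\rho(x,t)\geq\ell^{-N}$ and $t\geq2\ell^N$, then $\int_{B_{2\ell}(x)}\rho(t')\geq\eps_0$ for some $t'\in[t-2\ell^N,t]$.
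\end{lemma}

\begin{proof}
We use a doubling argument as in \cite{PQS}. Put $\ell_j=2^{-j}\ell$ and $(x_0,t_0)=(x,t)$. If $B_{\ell_j}(x_j)\times(t_j-\ell_j^N,t_j]$ contains a point where $\rho\geq\ell_{j+1}^{-N}$, call it $(x_{j+1},t_{j+1})$. All these cylinders lie in $B_{2\ell}(x)\times(t-2\ell^N,t]$, where $\rho$ is bounded, so the process stops at some $j$.

The solution $\ell_j^N\rho(x_j+\ell_jy,t_j+\ell_j^N\sg)$ is at most $2^N$ in $B_1\times(-1,0]$ and at least $1$ at $(0,0)$. By \eqref{pot} its drift is bounded by $C$ in $B_{1/2}\times(-1,0]$. Theorem C then bounds from below its mass in $B_1$ at $\sg=0$.
\end{proof}

\noindent{\bf The proof of Theorem \ref{modulus}.}
Fix a direction, say $e_1$, and $T'<T$. The function
$$
\Phi(a,t)=\int[x_1-a]_+\,\rho(x,t)\,dx
$$
is convex and $M$-Lipschitz in $a$. Let $A\geq1$ be the least number such that
\begin{equation}\label{A}
|\Phi(a,t_2)-\Phi(a,t_1)|\leq A(t_2-t_1)^{1/N},\qquad a\in\R,\quad0\leq t_1<t_2\leq T'.
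\end{equation}
It is finite by Theorem A, since the left side is at most $(M(t_2-t_1)\int_0^{T'}\!\int\rho|v|^2)^{1/2}$. We will show that $A\leq C$, by differentiating $\Phi$ only at hyperplanes which avoid the concentrations.

Assume first that $t_2/2\leq t_1<t_2$, and set
$$
r=A^{1-\frac2N}(t_2-t_1)^{\frac1N},\qquad\ell=\frac r{(11+16/\eps_0)A}.
$$
Then $2\ell^N\leq t_1$. Let $\omega\leq C/\ell$ be a smooth even probability density supported in $(-\ell,\ell)$, let $\psi=[\,\cdot\,]_+*\omega$, and put
$$
\Psi(a,t)=\int\psi(x_1-a)\rho\,dx,\qquad\widehat\Psi(a,t)=\max_{b\in\R}\Big\{\Psi(b,t)-\frac{\eps_0}{4r}(b-a)^2\Big\}.
$$
The function $\Psi=\Phi*\omega$ satisfies \eqref{A}, and $0\leq\widehat\Psi-\Phi\leq Cr$.

\medskip
{\bf STEP 1}: {\it Let $t\in[t_1,t_2]$ and let $b$ attain the maximum. Then}
\begin{equation}\label{slab}
\int_{|x_1-b|\leq\sg}\rho(t)\leq\frac{C\sg}r\quad\mbox{\it for }\sg\geq\ell,\qquad\rho(x,t)\leq\ell^{-N}\quad\mbox{\it for }|x_1-b|\leq2\ell .
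\end{equation}
Set $D_\sg(t')=\Psi(b+\sg,t')+\Psi(b-\sg,t')-2\Psi(b,t')$. By maximality and by direct computation, respectively,
$$
D_\sg(t)\leq\frac{\eps_0\sg^2}{2r},\qquad D_\sg(t')\geq\int[\sg-\ell-|x_1-b|]_+\,\rho(t').
$$
Applied to $D_{3\sg}(t)$, these give the first bound. If the second one failed, Lemma \ref{minmass} would provide $t'\in[t-2\ell^N,t]$ with $D_r(t')\geq\eps_0(r-5\ell)$. By \eqref{A} we would have $D_r(t)\geq\eps_0(r-5\ell)-8A\ell>\eps_0r/2$, a contradiction.

\medskip
{\bf STEP 2}: {\it $A\leq C$.} From the equation,
$$
\pa_t\Psi(b,t)=\int\omega(x_1-b)\rho^m-\frac1{2N\omega_N}\iint\big(\psi'(x_1-b)-\psi'(y_1-b)\big)\frac{x_1-y_1}{|x-y|^N}\rho(x)\rho(y).
$$
Take $b$ as in STEP 1. By \eqref{slab} the first term is at most $C\ell^{2-N}/r$. In the second one $0\leq\psi'\leq1$, and the integrand vanishes unless both $|x_1-b|$ and $|y_1-b|$ are at most $\ell+|x-y|$. Hence the pairs with $|x-y|\leq\ell$ contribute at most $C(\ell/r)\ell^{1-N}$. Those with $\sg<|x-y|\leq2\sg$, where $\sg=2^j\ell$, contribute at most $CM(\sg/r)\sg^{1-N}$. Summing over $j\geq0$,
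$$
|\pa_t\Psi(b,t)|\leq C\ell^{2-N}/r\leq CA^{N-2}r^{1-N}.
$$
Since $\pa_t\Psi$ is bounded and continuous for $t\leq T'$, $\widehat\Psi(a,\cdot)$ is Lipschitz, and its derivative equals $\pa_t\Psi(b,t)$ wherever it exists. Therefore
$$
|\Phi(a,t_2)-\Phi(a,t_1)|\leq Cr+CA^{N-2}r^{1-N}(t_2-t_1)\leq CA^{1-\frac2N}(t_2-t_1)^{\frac1N}.
$$
If $t_1<t_2/2$, the same bound follows by splitting $[t_1,t_2]$ at the points $2^{-j}t_2$. Thus $A\leq\max\{1,CA^{1-2/N}\}$, that is, $A\leq C$.

\medskip
{\bf STEP 3}: By scaling and translation we may take $R=1$ and $x_0=0$. Fourier inversion in polar coordinates gives
$$
\varphi(x)=\int_{S^{N-1}}g_e(x\cdot e)\,de,\qquad g_e(a)=\frac1{2(2\pi)^N}\int_\R|\xi|^{N-1}\widehat\varphi(\xi e)\exp(i\xi a)\,d\xi .
$$
The function $|\xi|^{N+1}\widehat\varphi(\xi e)$ is of class $C^3$ with rapidly decaying derivatives. So $|g_e''(a)|\leq C_\varphi(1+|a|)^{-3}$ and, as $g_e$ vanishes at infinity, $g_e(\sg)=\int g_e''(a)[\sg-a]_+\,da$. We conclude by using \eqref{A} in each direction $e$. \qed

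\section{\bf The Vanishing Lemma and the blow-up set}\label{sec3}

From now on $T<+\infty$. By Theorem \ref{modulus}, $\rho(t)$ has a weak limit $\rho(T)$ as $t\to T$, and the estimate of that theorem holds on $[0,T]$. Letting $R\to+\infty$ in it, we see that $\rho(T)$ has mass $M$.

\begin{lemma}\label{epsreg}
There is $\beta>0$ with the following property. Let $r^N\leq t_0\leq T$ and assume that $\rho(t_0)$ has mass at most $\eps_0/2$ in $B_r(x_0)$. Then
$$
r^N\rho+r^{N-2}c+r^{N-1}|\nabla c|\leq C\quad\mbox{for }|x-x_0|\leq r/4,\ |t-t_0|\leq(\beta r)^N,\ t<T .
$$
Moreover $r^N\rho(x_0+ry,t_0+r^N\sg)$ has a modulus of continuity depending only on $N,M$ for $|y|\leq\frac18$ and $|\sg|\leq\frac12\beta^N$.
\end{lemma}

\begin{proof}
Put $\ell=\beta r$ with $\beta\leq\frac18$. Suppose that $\rho(x,t)\geq\ell^{-N}$, where $|x-x_0|\leq r/2$ and $|t-t_0|\leq\ell^N$. By Lemma \ref{minmass}, $B_{3r/4}(x_0)$ has mass at least $\eps_0$ at a time $t'$ with $|t'-t_0|\leq3\ell^N$. By Theorem \ref{modulus}, $B_r(x_0)$ has mass at least $\eps_0-C\beta$ at time $t_0$, which is false for $\beta$ small. The remaining assertions follow from \eqref{pot} and Theorem C.
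\end{proof}

Let us fix $c_0=\eps_0/(8N\omega_N)$ and $\eta=2^{-N-2}c_0$.

\begin{lemma}[The Vanishing Lemma]\label{vanish}
There is $0<\theta<\min\{\frac14,\frac{\eps_0}4\}$ with the following property. Let $r^N\leq t<T$ and assume that $\nu=\rho(t)$ satisfies
\begin{equation}\label{neck}
\nu(B_{\theta r}(x_0))>\frac{\eps_0}4,\qquad\nu\big(\{\theta r\leq|x-x_0|\leq r/\theta\}\big)<\theta .
\end{equation}
Then, for $r/2\leq|x-x_0|\leq2r$,
\begin{equation}\label{van}
|x-x_0|^N\rho+|x-x_0|^{N-2}P[\rho]\leq\eta,\qquad|x-x_0|^{N-2}(x-x_0)\cdot\nabla c\leq-c_0 .
\end{equation}
\end{lemma}

\begin{proof}
Take $x_0=0$ and $r=1$. The ball $B_{1/4}(x)$ has mass less than $\theta$. By Lemma \ref{epsreg}, $\rho\leq C$ in $B_{1/16}(x)$, and the modulus of continuity forces $\rho(x,t)\to0$ as $\theta\to0$. This proves the first bound.

For $\theta$ small, the mass in $B_\theta$ contributes at most $-\frac32c_0$ to $|x|^{N-2}x\cdot\nabla c$. The annulus contributes $O(\theta^{1/N})$ by \eqref{pot}, and the exterior contributes $O(\theta^{N-1})$.
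\end{proof}

We say that a measure $\nu$ {\bf has a neck at} $(x_0,r)$ if \eqref{neck} holds. This is an open condition with respect to $x_0$ and to the weak convergence of $\nu$.

\medskip
By Lemma \ref{epsreg} with $t_0=T$, near any point where $\rho(T)$ has no atom of mass at least $\eps_0/2$, the functions $\rho(t)$ converge uniformly as $t\to T$. On the other hand every atom belongs to $\Sigma$. Therefore $\Sigma$ is finite and
\begin{equation}\label{collapse}
\rho(T)=\sum_{z\in\Sigma}M_z\delta_z+f,\qquad M_z\geq\frac{\eps_0}2,\qquad\rho(t)\to f\ \mbox{ in }C_{\rm loc}(\R^N\setminus\Sigma).
\end{equation}
Since $f\in L^1$, Lemma \ref{epsreg} applies with one fixed radius at all the points outside a given neighborhood of $\Sigma$. So $\rho$ is bounded there, and $\Sigma\neq\emptyset$ by Theorem A.

In the rest of the paper constants may depend on the solution. Fix $d>0$ such that $(2d)^N\leq T$, the balls $B_{4d}(z)$, $z\in\Sigma$, are disjoint, and $f$ has mass at most $\eps_0/2$ in each of them. Put $\dd(x)=\min\{d,\dist(x,\Sigma)\}$ and $R_0=1/\beta$. Using Lemma \ref{epsreg} with $r=|x-z|$ when $|x-z|\leq d$, we obtain, for $t$ close to $T$,
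\begin{equation}\label{outer}
\dd^N\rho+\dd^{N-2}c+\dd^{N-1}|\nabla c|\leq C\qquad\mbox{in }\{\dd\geq R_0\lm(t)\}.
\end{equation}

\section{\bf Energy estimates in self-similar variables}\label{sec4}

Fix $z\in\Sigma$. In the spirit of Giga--Kohn (\cite{GK}) we set
$$
s=-\log(T-t),\qquad u(y,s)=\lm^N\rho(z+\lm y,t),\qquad w(y,s)=\lm^{N-1}v(z+\lm y,t)+\frac yN,
$$
so that
\begin{equation}\label{ss}
\pa_su=-\dv(uw)=\Delta u^m-\dv\Big(u\Big(\nabla\Gamma*u+\frac yN\Big)\Big).
\end{equation}
A dot stands for $\frac d{ds}=\lm^N\frac d{dt}$, and $s$ is always large.

\begin{proposition}\label{diss}
For every $R>0$ we have $\displaystyle\int^{+\infty}\!\!\int_{B_R}u|w|^2\,dy\,ds<+\infty$.
\end{proposition}

\begin{proof}
We may assume that $R\geq R_0$ is large.

\medskip
{\bf STEP 1}: {\it The bounded function $\mathcal R(s)=\lm+\int_{\{\dd\geq R\lm\}}\frac\lm\dd\,\rho\,dx$ is integrable at $+\infty$.}

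Let $\zeta\in C_c^\infty(B_{2d}(z))$ be nonnegative and equal to $1$ in $B_d(z)$, and let $g=\min\{1,R\lm/|x-z|\}$. The function $g$ is superharmonic in $x$. For $R\lm<|x-z|<2d$ we have $\dot g=-g/N$ and, by \eqref{outer}, $\lm^N|\nabla c||\nabla g|\leq CR^{-N}g$. Testing \KS\ with $\zeta g$ we find
$$
\frac d{ds}\int\zeta g\rho\leq-\Big(\frac1N-\frac C{R^N}\Big)\int_{|x-z|>R\lm}\zeta g\rho+C_R\lm .
$$
We integrate in $s$ and sum over $z\in\Sigma$. The region $\{\dd=d\}$ contributes $O(\lm)$ to $\mathcal R$, and the claim follows.

\medskip
{\bf STEP 2}: Let $\chi\in C_c^\infty(B_{2R})$ be radial, with $0\leq\chi\leq1$ and $\chi=1$ in $B_R$. Let $\Theta\in C_c^\infty(B_{2R})$ satisfy $\nabla\Theta=\chi y$. Define
$$
E=\lm^{N-2}\F[\rho],\quad J=\sum_{z\in\Sigma}\int\Theta\Big(\frac{x-z}\lm\Big)\rho,\quad X=\sum_{z\in\Sigma}\chi\Big(\frac{x-z}\lm\Big)(x-z).
$$
We have $|\nabla X|\leq C$ and the Pohozaev type identity
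\begin{equation}\label{poho}
\int\rho\,v\cdot X=\int\rho^m\dv X-\frac{N-2}2\iint\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}\,\Gamma(x-x')\rho(x)\rho(x').
\end{equation}
The integrands agree with those of $(N-2)\F[\rho]$ when $x,x'$ lie in the same ball $B_{R\lm}(z)$. Pairs in different balls contribute $O(1)$, and all other terms are bounded by $C\int_{\{\dd\geq R\lm\}}(\rho^m+\rho c)$. Thus \eqref{outer} gives
$$
H:=\lm^{N-2}\int\rho\,v\cdot X=(N-2)E+O(\mathcal R).
$$
By Theorem A and by the equation, in the sense of distributions,
$$
\dot E\leq-\frac{N-2}NE-\lm^{2N-2}\int\rho|v|^2,\qquad\dot J=H+\frac1N\sum_{z\in\Sigma}\int\chi\Big(\frac{x-z}\lm\Big)\frac{|x-z|^2}{\lm^2}\rho .
$$
Since $\chi\geq\chi^2$, it follows that
\begin{equation}\label{mono}
\frac d{ds}\Big(E-\frac JN\Big)\leq-\int\rho\,\Big|\lm^{N-1}v+\frac X{N\lm}\Big|^2+C\mathcal R .
\end{equation}
By STEP 1, $E-J/N$ has a limit in $[-\infty,+\infty)$. The function $J$ is bounded and $\dot J\leq(N-2)E+C$, so the limit cannot be $-\infty$. It remains to integrate \eqref{mono}.
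\end{proof}

By a {\bf sequence of snapshots} we mean $u_n(y)=\varrho_n^N\rho(x_n+\varrho_ny,t_n)$, where $t_n\to T$ and $\varrho_n\to0$. We write $c_n=\Gamma*u_n$ and $u_nv_n=u_n\nabla c_n-\nabla u_n^m$. The sequence is {\bf $\kappa$-stationary} if $u_n^m\in H^1$ and
$$
\int_{B_R}u_n|v_n+\kappa y|^2\to0\qquad\mbox{for every }R>0.
$$
We denote by $\LL$ the set of the weak limits of $u(s_n)$, for $s_n\to+\infty$. It is weakly compact.

\begin{lemma}\label{limits}
Let $s_n\to+\infty$.
\begin{itemize}
\item[(a)] If $u(s_n)\wto\mu$, then $\mu(\R^N)=M_z$ and $u(s_n+\sg)\wto\mu$, locally uniformly in $\sg\in\R$. Moreover $\mu$ is the limit of a $\frac1N$-stationary sequence $u(s_n')$.
\item[(b)] If $r_n\to0$ and $\xi_n$ is bounded, any weak limit of $r_n^Nu(\xi_n+r_ny,s_n)$ is also the limit of a $0$-stationary sequence.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take $\varphi\in C^\infty_c$ with $\varphi(0)=1$, and apply Theorem \ref{modulus} between the times $t_n$ and $T$, with radius $R\lm(t_n)$. We obtain $|\int\varphi(y/R)\,d\mu-M_z|\leq C/R$, whence $\mu(\R^N)=M_z$. The other assertions follow from \eqref{ss} and Proposition \ref{diss}, with $s_n'\in(s_n,s_n+1)$ chosen by a diagonal argument.

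(b) Put $\lm_n=\lm(t_n)$, $\varrho_n=r_n\lm_n$ and $\rho_n(y,\sg)=\varrho_n^N\rho(z+\lm_n\xi_n+\varrho_ny,t_n+\varrho_n^N\sg)$. For any $R'$, Proposition \ref{diss} gives
$$
\lm_n^{N-2}\int_{t_n-\lm_n^N}^{t_n}\int_{B_{R'\lm_n}(z)}\rho|v|^2\leq C_{R'}.
$$
Hence the velocity of $\rho_n$ satisfies $\int_{-1}^0\int_{B_R}\rho_n|v_n|^2\leq Cr_n^{N-2}\to0$ for every $R$. So there are $\sg_n\to0$ such that $\rho_n(\sg_n)$ is $0$-stationary. By Theorem \ref{modulus}, it has the same limits as $\rho_n(0)$.
\end{proof}

\section{\bf Spikes condensation and mass quantization}\label{sec5}

Lemmas \ref{epsreg} and \ref{vanish} are scale invariant, so they apply to any sequence of snapshots, at all bounded radii, for $n$ large. If $u_n\wto\mu$, Lemma \ref{epsreg} shows that $\mu=\sum_{i=1}^ka_i\delta_{y_i}+U$ with $a_i\geq\eps_0/2$, and that
\begin{equation}\label{conv}
u_n\to U,\qquad\nabla c_n\to\nabla\Gamma*\mu\qquad\mbox{locally uniformly in }\R^N\setminus\{y_1,\dots,y_k\}.
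\end{equation}
In a stationary limit, the smallness in the Vanishing Lemma becomes an exact vacuum.

\begin{lemma}\label{equil}
Let $\mu$ be the limit of a $\kappa$-stationary sequence, with $\mu(\R^N)>\eps_0/4$.
\begin{itemize}
\item[(a)] Assume that some sequence of snapshots converging to $\mu$ has necks at $(\xi_n,r)$, with $\xi_n\to\xi$. This is the case if $\mu$ has a neck at $(\xi,r)$. If $\kappa(|\xi|+r)r^{N-1}\leq c_0/2$, then $U=0$ on $\pa B_r(\xi)$.
\item[(b)] The measure $\mu$ is a $\kappa$-equilibrium.
\end{itemize}
\end{lemma}

\begin{proof}
Put $W=\Gamma*\mu+\frac\kappa2|y|^2$. By \eqref{conv}, $\nabla U^m=U\nabla W$ away from the atoms, so that $P[U]-W$ is locally constant in $\{U>0\}$. Hence, along a segment which starts in $\{U>0\}$, avoids the atoms and on which $W$ increases, $U$ stays positive and $P[U]$ has the same increments as $W$.

(a) The bounds \eqref{van} pass to the limit in $\{r/2\leq|y-\xi|\leq r\}$. Along a radius, from $\pa B_r(\xi)$ to $\pa B_{r/2}(\xi)$, $W$ increases by at least $\frac{c_0}4r^{2-N}$. At the end point $P[U]\leq\eta(r/2)^{2-N}<\frac{c_0}4r^{2-N}$. So $U$ vanishes at the initial point.

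(b) For all small $r$, $\mu$ has a neck at $(y_i,r)$, whence $U=0$ near $y_i$. If $\kappa=0$, we apply (a) at $(0,r)$ for all large $r$ and find that $U$ has compact support. If $\kappa>0$, then $U$ and $\nabla\Gamma*\mu$ are bounded outside a large ball by Lemma \ref{epsreg}. Outside a possibly larger ball $W$ increases to $+\infty$ along the rays, and so $U=0$ there.

Finally, let $\zeta$ be a cut-off function equal to $1$ near $y_i$, whose support meets $\supp\mu$ only at $y_i$. Since $\nabla\Gamma$ is odd, along the stationary sequence we have the vectorial identity
$$
\int\zeta u_n(v_n+\kappa y)=\int u_n^m\nabla\zeta+\int\zeta u_n\big(\nabla\Gamma*((1-\zeta)u_n)+\kappa y\big).
$$
In the limit we obtain the last condition in Definition \ref{def:eq}.
\end{proof}

Next we classify the entire limits. Without atoms the result is known (\cite{CHVY}). To allow for atoms, we adapt the classical chord argument of Lichtenstein (\cite{L}).

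\begin{lemma}\label{liouville}
A nonzero $0$-equilibrium is either a single atom or of the form $\ell^{-N}V((y-y_0)/\ell)$.
\end{lemma}

\begin{proof}
Put $c=\Gamma*\mu$, which is of class $C^1$ near $\supp U$. Call a chord any maximal open segment parallel to $e_1$ and contained in $\{U>h\}$, for some $h>0$. At its two ends $U=h$, so $c$ takes the same value there.

Let $\alpha$ be the supremum of the first coordinates of the atoms and of the midpoints of the chords. Write $y'$ for the reflection of $y$ in the hyperplane $\Pi=\{y\cdot e_1=\alpha\}$. The half-space $\{y\cdot e_1>\alpha\}$ contains no atom. In it $U(y)\leq U(y')$, since any chord through $y$ contains $y'$. Therefore $\mu$ is the sum of a measure symmetric about $\Pi$ and of a measure $\nu\geq0$ carried by $\{y\cdot e_1<\alpha\}$.

Suppose that $\nu\neq0$. Then $c(y')>c(y)$ for $y\cdot e_1>\alpha$, and $\pa_1c<0$ on $\Pi\cap\supp U$. An atom on $\Pi$ would be subject to a nonzero force, so there is none. Hence $\alpha$ is approached by midpoints of chords, whose ends converge along a subsequence to points $y,y'\in\supp U$. If $y\neq y'$ we get $c(y)=c(y')$. If $y=y'$, Rolle's theorem gives $\pa_1c(y)=0$. Both are impossible.

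Thus $\mu$ is symmetric about $\Pi$, and $\Pi$ contains the barycenter $y_0$, all the atoms and all the midpoints. As the direction is arbitrary, $y_0$ is the only possible atom, and $U$ is radial and nonincreasing about $y_0$. If $y_0$ is an atom, $U$ vanishes near it and so $U\equiv0$. Otherwise $-\Delta P[U]=U$ in the ball $\{U>0\}$, and we conclude by scaling and uniqueness for the radial ODE.
\end{proof}

\begin{proposition}[Quantization]\label{quant}
Let $s_n\to+\infty$, $u(s_n)\wto\mu$, and let $y_0$ be an atom of $\mu$. Then $\mu(\{y_0\})=M_c$. Moreover, let $\xi_n$ be a maximum point of $u(s_n)$ in a small fixed closed ball about $y_0$, and let $\ell_n=u(\xi_n,s_n)^{-1/N}$. Then $\xi_n\to y_0$, $\ell_n\to0$ and
$$
\ell_n^Nu(\xi_n+\ell_ny,s_n)\to V(y)\qquad\mbox{locally uniformly.}
$$
\end{proposition}

\begin{proof}
By Lemmas \ref{limits} and \ref{equil}, $\mu$ is a $\frac1N$-equilibrium. Put $a=\mu(\{y_0\})$ and fix $\varrho>0$ such that $\mu(\overline B_{3\varrho}(y_0))=a$.

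\medskip
{\bf STEP 1}: {\it There is no residual mass in the neck.}

Let $u_n=u(s_n')$ be the stationary sequence of Lemma \ref{limits}(a). Among the balls centered in $\overline B_\varrho(y_0)$ and with $u_n$-mass $a-\theta/2$, let $B_{r_n}(b_n)$ have the least radius. Then $r_n\to0$ and $b_n\to y_0$. Along a subsequence $r_n^Nu_n(b_n+r_ny)\wto\widetilde\mu$, where $a-\theta/2\leq\widetilde\mu(\R^N)\leq a$. By Lemmas \ref{limits}(b) and \ref{equil}, $\widetilde\mu$ is a $0$-equilibrium. Choose $K\geq1/\theta$ such that $\supp\widetilde\mu\subset B_K$.

For $n$ large, $u_n$ has a neck at $(b_n,r)$ for all $r\in[Kr_n,\theta\varrho]$. Let $\zeta_n$ be the function of $|y-b_n|$ which rises linearly from $0$ to $1$ on $[Kr_n,2Kr_n]$, falls linearly to $0$ on $[\theta\varrho/2,\theta\varrho]$, equals $1$ in between and vanishes elsewhere. Put $Y_n=\zeta_n|y-b_n|^{N-2}(y-b_n)$. Since $(2N-2)\eta\leq c_0/2$, \eqref{van} yields
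$$
\int u_nv_n\cdot Y_n=\int u_n^m\dv Y_n+\int u_n\nabla c_n\cdot Y_n\leq-\frac{c_0}2\int\zeta_nu_n+C\!\!\int_{Kr_n\leq|y-b_n|\leq2Kr_n}\!\!u_n .
$$
The last term tends to zero by the choice of $K$. So does the left side, because $\int u_n|Y_n|^2\to0$ and $u_n|v_n|^2$ is bounded in $L^1_{\rm loc}$. Thus $\int\zeta_nu_n\to0$, which means that $\widetilde\mu(\R^N)=a$.

\medskip
{\bf STEP 2}: If $\widetilde\mu$ were a single atom, some ball of radius $r_n/2$ would have mass tending to $a$, against the minimality of $r_n$. So $a=M_c$ by Lemma \ref{liouville}.

\medskip
{\bf STEP 3}: Clearly $\ell_n\to0$, and $\xi_n\to y_0$ by \eqref{conv}. Any limit of $\ell_n^Nu(\xi_n+\ell_ny,s_n)$ is bounded by $1$. By \eqref{conv} the convergence is locally uniform, so the limit equals $1$ at the origin. Its mass is at least $\eps_0/2$, since otherwise Lemma \ref{epsreg} would give $1\leq Cr^{-N}$ for every $r$. By Lemmas \ref{limits}(b), \ref{equil} and \ref{liouville}, it is $V$.
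\end{proof}

The regular part is handled by the isoperimetric inequality on the level sets, as in \cite{T} and in the energy estimates of \cite{BJW}.

\begin{lemma}\label{level}
If $\Omega$ is a component of the plasma region of a $\frac1N$-equilibrium, then $\int_\Omega U>M_c$.
\end{lemma}

\begin{proof}
The function $P=P[U]$ vanishes on $\pa\Omega$ and solves $-\Delta P=U-1$ in $\Omega$, where $U=g(P)$ and $g(h)=(h/(p+1))^p$. In particular it is smooth in $\Omega$. For $0<h<\max_\Omega P$ define $e(h)$ and $r(h)$ by
$$
e(h)=\int_{\Omega\cap\{P>h\}}U,\qquad\sg(h):=|\Omega\cap\{P>h\}|=\omega_Nr(h)^N .
$$
By Sard's lemma, the co-area formula, and the Schwarz and isoperimetric inequalities, for a.e. $h$,
$$
(N\omega_Nr^{N-1})^2\leq\int_{\Omega\cap\{P=h\}}|\nabla P|\int_{\Omega\cap\{P=h\}}\frac1{|\nabla P|}\leq(e-\sg)(-\sg')<e\,(-\sg').
$$
This reads $N\sg<(N-2)\Gamma(r)\,e\,(-\sg')$. Let $U^*$ be the symmetric decreasing rearrangement of $U1_\Omega$. We multiply by $g(h)$ and integrate. Since $U^m=\int_0^Pg$, Newton's theorem gives
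$$
N\int(U^*)^m<(N-2)\int\Gamma(y)\Big(\int_{B_{|y|}}U^*\Big)U^*(y)\,dy=\frac{N-2}2\int U^*\,\Gamma*U^* .
$$
Hence $\F[U^*]<0$, and the claim follows from Theorem B.
\end{proof}

We will use these facts in the following form. Let $\mu\in\LL$ and assume that $U=0$ on the boundary of an open ball. Then
\begin{equation}\label{count}
\begin{array}{c}\mbox{in that ball $\mu$ consists of atoms, each of mass $M_c$,}\\
\mbox{and of whole components, each of mass larger than $M_c$.}\end{array}
\end{equation}

\begin{lemma}\label{isol}
There is $r_*>0$ such that $\mu(B_{r_*}(y_0)\setminus\{y_0\})=0$ for every $\mu\in\LL$ and every atom $y_0$ of $\mu$.
\end{lemma}

\begin{proof}
By \eqref{outer} all the atoms lie in $\overline B_{R_0}$. If the claim were false, we could find $\mu_n\wto\mu$ in $\LL$ and atoms $y_n\to y_0$ of $\mu_n$ with $\mu_n(B_{1/n}(y_n)\setminus\{y_n\})>0$. Then $y_0$ is an atom of $\mu$. For a small fixed $r$ we have $\mu(\overline B_r(y_0))=M_c$, and $\mu$ has a neck at $(y_0,r)$. For $n$ large $\mu_n$ has the same neck. Lemma \ref{equil}(a) and \eqref{count} then give $\mu_n(B_r(y_0))\geq2M_c$, a contradiction.
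\end{proof}

\section{\bf Absence of spikes and the proof of Theorem \ref{main}}\label{sec6}

Fix $r>0$ so small that
\begin{equation}\label{choice}
\frac{2r}\theta\leq\min\{1,r_*\},\qquad rM\leq M_c,\qquad R_0+3\leq2\gamma,\quad\mbox{where }\gamma=\frac{c_0}4(2r)^{1-N}.
\end{equation}
By \eqref{outer}, after reducing $r$, there is $s_0$ such that for $s\geq s_0$ the density $u(s)$ has no neck at any $(\xi,r)$ with $|\xi|=R_0+1$. We take $s_0$ so large that Lemma \ref{vanish} applies to $u(s)$ at radius $r$.

\begin{lemma}[The Trapping Lemma]\label{trap}
Let $s_0\leq s_1<s_2$ and let $\xi:[s_1,s_2]\to B_{R_0+1}$ be a $C^1$ curve with $|\dot\xi|\leq1$. If $u(s)$ has a neck at $(\xi(s),r)$ for all $s\in[s_1,s_2]$, then
$$
\int_{B_r(\xi(s_1))}u(s_1)\leq\int_{B_{2r}(\xi(s_2))}u(s_2).
$$
\end{lemma}

\begin{proof}
In the frame centered at $\xi(s)$, equation \eqref{ss} becomes $\pa_su=\dv(\nabla u^m-uB)$, where
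$$
B=\nabla\Gamma*u+\frac{y+\xi}N-\dot\xi,\qquad\dv B=1-u .
$$
In the annulus $\mathcal A=\{r\leq|y|\leq2r\}$, \eqref{van} and \eqref{choice} give
$$
B\cdot\frac y{|y|}\leq-2\gamma,\qquad u\leq\frac\gamma{2r},\qquad P[u]\leq\frac{\gamma r}2 .
$$
Define $\bar u$ in $\mathcal A$ by $P[\bar u]=\bar P:=\gamma(2r-|y|)$, and put $\bar F=\nabla\bar u^m-\bar uB$. Then $\bar F=0$ on $\pa B_{2r}$. Since $\Delta\bar P\leq0$,
\begin{equation}\label{super}
\dv\bar F=\bar u\Big(p\,\frac{\nabla\bar P\cdot(\nabla\bar P-B)}{\bar P}+\Delta\bar P+u-1\Big)\leq\bar u\Big(-\frac{p\gamma}r+u\Big)\leq0 .
\end{equation}

Let $H_\eps(\sg)=\min\{1,[\sg]_+/\eps\}$. For $a\geq0$ put
$$
h_\eps(a,y)=a\quad\mbox{if }|y|<r,\qquad h_\eps(a,y)=\int_0^aH_\eps(\bar u^m(y)-\sg^m)\,d\sg\quad\mbox{if }y\in\mathcal A,
$$
and let $\phi=\pa_ah_\eps(u,y)$. For $\eps$ small, $\phi=1$ on $\pa B_r$ and $\phi=0$ on $\pa B_{2r}$, so that $\phi\in L^2(s_1,s_2;H^1_0(B_{2r}))$. By concavity,
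$$
h_\eps(u(s),y)-h_\eps(u(s-\tau),y)\geq\phi(s)\big(u(s)-u(s-\tau)\big).
$$
As in \cite{AL}, we divide by $\tau$, integrate and let $\tau\to0^+$, using that $\pa_su\in L^2(s_1,s_2;H^{-1}(B_{2r}))$. With $Z=\bar u^m-u^m$ we obtain
\begin{align*}
\Big[\int_{B_{2r}}h_\eps(u,y)\,dy\Big]_{s_1}^{s_2}&\geq-\int_{s_1}^{s_2}\!\!\int_{\mathcal A}(\nabla u^m-uB)\cdot\nabla\phi\\
&=\int_{s_1}^{s_2}\!\!\int_{\mathcal A}H_\eps'(Z)\big(\nabla Z-(\bar u-u)B\big)\cdot\nabla Z-\int_{s_1}^{s_2}\!\!\int_{\mathcal A}(1-\phi)\dv\bar F .
\end{align*}
The last term, with its sign, is nonnegative by \eqref{super}. Where $H_\eps'(Z)\neq0$ we have $|\bar u-u|\leq\eps^{1/m}$. By Young's inequality the other term is at least $-C\eps^{\frac2m-1}$, which tends to zero because $m<2$.

As $\eps\to0$ we conclude that $\int_{B_r}u+\int_{\mathcal A}\min\{u,\bar u\}$ is not larger at $s_1$ than at $s_2$, which proves the lemma.
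\end{proof}

\begin{theorem}\label{nospikes}
No measure in $\LL$ has an atom.
\end{theorem}

\begin{proof}
By contradiction, assume that $s_n\to+\infty$, $u(s_n)\wto\mu$, and that $y_0$ is an atom of $\mu$. Let $\zeta\in C_c^\infty(B_{r/2})$, with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_{r/4}$. We follow the spike backward in time by solving
\begin{equation}\label{ode}
\dot\xi_n=-\frac1{M_c}\int(y-\xi_n)\,\zeta(y-\xi_n)\,u(y,s)\,dy,\qquad\xi_n(s_n)=y_0 .
\end{equation}
By \eqref{choice}, $|\dot\xi_n|\leq1$. Let $a_n\geq s_0$ be the least number such that $u(s)$ has a neck at $(\xi_n(s),r)$ for all $s\in(a_n,s_n]$. For $n$ large, $a_n<s_n$. On that interval $|\xi_n|<R_0+1$, by the choice of $r$ and $s_0$. The Trapping Lemma and Lemma \ref{isol} give
\begin{equation}\label{upper}
\sup_{a_n\leq s\leq s_n}\int_{B_r(\xi_n(s))}u(s)\leq\int_{B_{2r}(y_0)}u(s_n)=M_c+o(1).
\end{equation}

{\bf STEP 1}: {\it Along any subsequence, if $a_n\leq\sg_n\leq s_n$ and $\sg_n\to+\infty$, then $u(\xi_n(\sg_n)+\cdot\,,\sg_n)\wto M_c\delta_0$ in $B_{r_*}$.}

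By Lemma \ref{limits}(a) we may assume that $u(\sg_n+\sg)\wto\mu'\in\LL$ and $\xi_n(\sg_n+\sg)\to\bar\xi(\sg)$, locally uniformly in $\sg$. The curve $\bar\xi$ solves the equation in \eqref{ode} with $\mu'$ in place of $u$. By Lemma \ref{isol}, within distance $r/4$ of an atom $y_*$ of $\mu'$ this equation reads
\begin{equation}\label{lin}
\frac{d\bar\xi}{d\sg}=\bar\xi-y_* .
\end{equation}
It is enough to show that $\bar\xi$ is constant and equal to an atom of $\mu'$. If $s_n-\sg_n$ is bounded, then $\mu'=\mu$ and $\bar\xi$ passes through $y_0$, so $\bar\xi\equiv y_0$.

Otherwise we may assume that $s_n-\sg_n\to+\infty$. The necks give $\mu'(\overline B_{\theta r}(\bar\xi(\sg)))>0$ for all $\sg\geq0$. By Lemma \ref{equil}(a), the regular part of $\mu'$ vanishes on $\pa B_r(\bar\xi(1))$, while $\mu'(B_r(\bar\xi(1)))\leq M_c$ by \eqref{upper}. In view of \eqref{count}, in this ball $\mu'$ is a single atom $y_*$. By Lemma \ref{isol} and continuity, $|\bar\xi(\sg)-y_*|\leq\theta r$ for all $\sg\geq0$. The only such solution of \eqref{lin} is $\bar\xi\equiv y_*$.

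\medskip
{\bf STEP 2}: {\it There is a $C^1$ curve $\xi(s)$, defined for all large $s$, such that $|\dot\xi|\leq1$ and}
\begin{equation}\label{track}
\int_{B_r(\xi(s))}u(s)\leq M_c,\qquad u(\xi(s)+\cdot\,,s)\wto M_c\delta_0\ \mbox{\it in }B_{r_*}\ \mbox{\it as }s\to+\infty .
\end{equation}

The sequence $a_n$ is bounded. If not, STEP 1 with $\sg_n=a_n$ would show that $u(a_n)$ has a neck at $(\xi_n(a_n),r)$ for some $a_n>s_0$. This is an open condition, so $a_n$ would not be minimal.

Hence a subsequence of $\xi_n$ converges, locally uniformly on a half-line, to a solution $\xi$ of the equation in \eqref{ode}. The inequality in \eqref{track} follows from \eqref{upper}. For the convergence, given $\sg_k\to+\infty$, we apply STEP 1 with indices $n_k$ so large that $s_{n_k}\geq\sg_k$ and $|\xi_{n_k}(\sg_k)-\xi(\sg_k)|\leq1/k$.

\medskip
{\bf STEP 3}: {\it The core and the halo.}

Let $y_*(s)$ be a maximum point of $u(s)$ in $\overline B_r(\xi(s))$, and put $\ell(s)=u(y_*(s),s)^{-1/N}$. By \eqref{track} and Proposition \ref{quant}, as $s\to+\infty$,
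\begin{equation}\label{shape}
\ell\to0,\qquad y_*-\xi\to0,\qquad\ell^Nu(y_*+\ell y,s)\to V(y)\ \mbox{ locally uniformly.}
\end{equation}
Let $K$ be a large constant such that $\supp V\subset B_{K/2}$, and set
$$
g=u\,1_{B_{K\ell}(y_*)},\qquad D=B_r(\xi)\setminus B_{K\ell}(y_*),\qquad q=\int_Du .
$$
In what follows the constants do not depend on $K$, provided that $s$ is large depending on $K$. By \eqref{track} we have $\int g\leq M_c-q$. Theorem B and \eqref{shape} therefore give $c_1>0$ such that
\begin{equation}\label{coerc}
(N-2)\F[g]\geq c_1\,q\,\ell^{2-N}.
\end{equation}
By \eqref{track} and \eqref{shape}, the mass of $B_{2r}(\xi)\setminus B_{K\ell/2}(y_*)$ tends to zero. So Lemma \ref{epsreg} applies at each point of $D$ with radius $K\ell/2$, and
\begin{equation}\label{halo}
\int_D\big(u^m+u\,\Gamma*u\big)\leq Cq\,(K\ell)^{2-N}.
\end{equation}

{\bf STEP 4}: {\it The spike expands.}

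Let $b(s)$ be the barycenter of $\zeta(y-\xi)u$, and put
$$
\phi(y,s)=\frac12|y-b|^2\zeta(y-\xi),\qquad I(s)=\int\phi\,u\,dy>0 .
$$
Then $|D^2\phi|\leq C$, and $I(s)\to0$ by \eqref{track}. We will reach a contradiction by showing that $\dot I>0$ for $s$ large.

Write $c'=\Gamma*(u1_{B_r(\xi)})$ and $G=\nabla(\Gamma*u-c')+y/N$. In $B_{r/2}(\xi)$ the field $G$ is bounded in $C^2$, and $\dv G=1$. When we differentiate $I$, the term containing $\dot b$ vanishes by the definition of $b$. The term containing $\dot\xi$ is supported in $D$. So \eqref{ss} gives
$$
\dot I=\int u^m\Delta\phi+\int u\nabla\phi\cdot\nabla c'+\int u\nabla\phi\cdot G+O(q).
$$
We symmetrize the second integral over $B_r(\xi)\times B_r(\xi)$, as in \eqref{poho}. On the core $\nabla\phi=y-b$, and all other contributions are controlled by \eqref{halo}. Thus
$$
\int u^m\Delta\phi+\int u\nabla\phi\cdot\nabla c'\geq(N-2)\F[g]-Cq\,(K\ell)^{2-N}.
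$$
Let $b_*$ be the barycenter of $g$. Then $|b-b_*|\leq Cq$, and $b_*=y_*+o(\ell)$ by \eqref{shape}. Since $\int\zeta(y-\xi)\,u\,(y-b)=0$,
\begin{align*}
\int u\nabla\phi\cdot G&=\int\zeta(y-\xi)\,u\,(y-b)\cdot\big(G(y)-G(b_*)\big)+O(q)\\
&=\int g\,(y-b_*)\cdot\big(G(y)-G(b_*)\big)+O(q)\\
&=\ell^2\Big(\frac1N\int|y|^2V+o(1)\Big)+O(q).
\end{align*}
In the last line we used Taylor's formula, \eqref{shape}, the radial symmetry of $V$ and $\dv G=1$. Together with \eqref{coerc}, this yields
$$
\dot I\geq q\,\ell^{2-N}\big(c_1-CK^{2-N}-C\ell^{N-2}\big)+\ell^2\Big(\frac1N\int|y|^2V+o(1)\Big).
$$
Fix $K$ such that $CK^{2-N}\leq c_1/2$. Then $\dot I>0$ for all large $s$, which is incompatible with $0<I\to0$.
\end{proof}

\noindent{\bf The proof of Theorem \ref{main}.}
Let $t_n\to T$. By Lemmas \ref{limits} and \ref{equil}, Theorem \ref{nospikes} and \eqref{conv}, along a subsequence the rescaled solutions at each $z\in\Sigma$ converge locally uniformly in $\R^N$ to a profile $U_z$ of mass $M_z$. By Lemma \ref{level} each component of $\{U_z>0\}$ has mass larger than $M_c$. In particular $M_z>M_c$, and (ii) follows from \eqref{collapse}.

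The upper bound in (i) follows from this convergence in $\{\dd\leq R_0\lm\}$, and from \eqref{outer} elsewhere. At a maximum point of $U_z$ we have $U_z-1=-\Delta P[U_z]\geq0$, which gives the lower bound.

Finally put $f_n=f+\sum_z\lm_n^{-N}U_z((\cdot-z)/\lm_n)$, and let $B_R$ contain the supports of the $U_z$. The integral of $[f_n-\rho(t_n)]_+$ over the balls $B_{R\lm_n}(z)$ tends to zero by the uniform convergence. Outside these balls $f_n=f$, and the integral tends to zero by \eqref{collapse} and dominated convergence. Since $f_n$ and $\rho(t_n)$ both have mass $M$, (iii) follows. \qed

\medskip
\noindent{\bf The proof of Corollary \ref{cor}.}
By \eqref{outer}, the proof of Lemma \ref{equil}(b) places the supports of all the limit profiles in one ball $B_R$. We take $R$ large and use it to define $J$ as in Proposition \ref{diss}. Along a sequence as in (iii), put $Q=\sum_z\int|y|^2U_z$.

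By (iii) we have $\mathcal R\to0$, so that \eqref{outer} and the uniform convergence give $E\to\sum_z\F[U_z]$. The velocity of a profile is $-y/N$. Hence \eqref{poho} with $X=y$ yields $(N-2)\F[U_z]=-\frac1N\int|y|^2U_z$. Therefore
$$
E\to-\frac Q{N(N-2)},\qquad J\to\frac Q2+\Theta(0)\sum_{z\in\Sigma}M_z .
$$
Since $E-J/N$ converges as $t\to T$, the number $Q$ does not depend on the sequence. \qed

\end{document}
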